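\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\one{\mathbf{1}}
\newcommand\eps{\varepsilon}
\newcommand\KK{\mathcal{K}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}
\title[Local smoothing on polygons and polyhedra]{Local smoothing for the wave equation\\ on polygons and polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Sogge's local smoothing conjecture for the Dirichlet and Neumann wave equations on every polygon, and on every compact flat surface with conical singularities, on time intervals of arbitrary length. On every polyhedron in $\R^3$ we show that, for short times, the conjectured estimate follows from its Euclidean counterpart. We also obtain the sharp fixed-time $L^p$ estimates, up to the endpoint. The main ingredient is a factorization of the wave group through the Euclidean one by time-independent operators which are almost bounded on $L^p$. It is derived from the explicit geometric and diffractive parts of the kernel on a cone.
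\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{The setting and motivation}
Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a bounded domain whose closure is a finite union of simplices and a topological manifold with boundary $\partial\Omega$. We call $\Omega$ a \emph{polygon} if $d=2$ and a \emph{polyhedron} if $d=3$. No convexity or condition on the angles is assumed. We write $\Delta\ge0$ for the Dirichlet or the Neumann Laplacian, and we study the half-wave group $e^{-it\sqrt\Delta}$ on $L^p(\Omega)$.

On $\R^d$, Miyachi \cite{Mi} and Peral \cite{Pe} proved that
\begin{equation}\label{fixed-E}
\|e^{-it\sqrt\Delta}f\|_{L^p(\R^d)}\le C_t\|(1+\Delta)^{\sigma/2}f\|_{L^p(\R^d)},\qquad \sigma\ge(d-1)\big|\tfrac12-\tfrac1p\big|,
\end{equation}
for $1<p<\infty$. Sogge \cite{So} conjectured that averaging in time gives, for $2\le p<\infty$,
\begin{equation}\label{LS-E}
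\begin{gathered}
\|e^{-it\sqrt\Delta}f\|_{L^p([0,1]\times\R^d)}\le C\|(1+\Delta)^{\sigma/2}f\|_{L^p(\R^d)}\\
\text{for all }\ \sigma>\sigma_d(p):=\max\big\{0,\tfrac{d-1}2-\tfrac dp\big\}.
\end{gathered}
\end{equation}
The usual formulation on $[1,2]$ is equivalent by rescaling. For $d=2$, \eqref{LS-E} was proved for all $p$ by Guth, Wang and Zhang \cite{GWZ}. For $d=3$ it was proved for $p\ge4$ by Bourgain and Demeter \cite{BD}. The critical case $p=3$, which gives all $p$ by interpolation, is the main theorem of the recent preprint \cite{OA}. For smooth manifolds without boundary we refer to \cite{BHS,GLMX}.

Much less is known in the presence of corners. After the work of Cheeger and Taylor \cite{CT} on cones, Strichartz and spectral cluster estimates on flat cones and polygons were proved in \cite{BFHM,BFM1,BFM2}. In all of these the data are measured in $L^2$. M\"uller and Seeger \cite{MS} obtained $L^p$ bounds on cones in mixed norms, with $L^2$ in the angular variable. For a single Aharonov--Bohm pole, Euclidean $L^p$ estimates can be transferred by the intertwining operators of \cite{FSWZZ}. To our knowledge, neither \eqref{fixed-E} nor \eqref{LS-E} was known on a general polygon, even up to the endpoint.

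There are two difficulties. First, a diffracted wave is as strong as the incident one near a shadow boundary. After two such diffractions the propagator is already associated with four intersecting Lagrangians \cite{FHH}. Second, unlike estimates with $L^2$ data, \eqref{LS-E} cannot be iterated in time, because restarting the evolution costs the loss in \eqref{fixed-E}. One therefore has to control arbitrarily many diffractions at once. A similar problem arises instantly at a vertex of a polyhedron, where several edges meet.

\subsection{Main results}
For $\kappa\in\{0,1\}$ and $\beta>0$, let $M_\beta$ be the model cone with metric
\[
dr^2+w(r)^2d\theta^2,\qquad\theta\in\R/\beta\Z,
\]
where $w(r)=r$, $r>0$, if $\kappa=0$, and $w(r)=\sin r$, $0<r<\pi$, if $\kappa=1$. Thus $M:=M_{2\pi}$ is $\R^2$ or $\mathbb S^2$.

\begin{definition}
A cone surface of curvature $\kappa$ is a compact surface $X$ in which every point is the center of a ball isometric to a ball $\{r<r_0\}$ of some $M_\beta$. The points with $\beta\ne2\pi$ are the cone points, and $X^\circ$ is their complement. On $X$ we use the Friedrichs Laplacian $\Delta\geq0$.
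\end{definition}

\begin{theorem}[Polygons]\label{thm:2}
Let $\Omega$ be a polygon with Dirichlet or Neumann boundary condition, or a flat cone surface. Then for every $T>0$:

$\bullet$ $($Local smoothing$)$ if $2\le p<\infty$ and $\sigma>\max\{0,\frac12-\frac2p\}$,
\begin{equation}\label{LS}
\|e^{-it\sqrt\Delta}f\|_{L^p([0,T]\times\Omega)}\le C\|(1+\Delta)^{\sigma/2}f\|_{L^p(\Omega)};
\end{equation}

$\bullet$ $($Fixed time$)$ if $1<p<\infty$ and $\sigma>|\frac12-\frac1p|$,
\begin{equation}\label{fixed}
\sup_{0\le t\le T}\|e^{-it\sqrt\Delta}f\|_{L^p(\Omega)}\le C\|(1+\Delta)^{\sigma/2}f\|_{L^p(\Omega)}.
\end{equation}
\end{theorem}

\begin{theorem}[Polyhedra]\label{thm:3}
Let $\Omega\subset\R^3$ be a polyhedron with Dirichlet or Neumann boundary condition. There is $T=T(\Omega)>0$ such that:

$\bullet$ $($Local smoothing$)$ if $2\le p<\infty$ is an exponent for which \eqref{LS-E} holds in $\R^3$, then \eqref{LS} holds for all $\sigma>\max\{0,1-\frac3p\}$;

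$\bullet$ $($Fixed time$)$ \eqref{fixed} holds for $1<p<\infty$ and $\sigma>|1-\frac2p|$.
\end{theorem}

\begin{remark}
The hypothesis in Theorem \ref{thm:3} holds for $p\ge4$ by \cite{BD}, and for every $p\geq2$ by \cite{OA}. The preprint \cite{OA} is not used anywhere else.
\end{remark}

\begin{remark}
None of the thresholds for $\sigma$ can be lowered, since the Euclidean counterexamples can be placed in a small interior ball. We do not treat the endpoint values of $\sigma$, long times for $d=3$, or dimensions $d\ge4$.
\end{remark}

\subsection{Strategy of the proof}
On a space of curvature $\kappa$ we put
\[
P=\sqrt{\Delta+\kappa/4},\qquad U(t)=e^{-itP}.
\]
The subscripts $\beta$ and $0$ indicate operators on $M_\beta$ and $M$. A \emph{frequency cutoff} is a function in $C_c^\infty((0,\infty))$, and $\chi\prec\chi_1$ means that $\chi_1=1$ near $\supp\chi$. Both theorems come from the following result.

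\begin{proposition}[Factorization of the wave group]\label{prop:fact}
Let $X$ be a cone surface of curvature $\kappa$ and let $T>0$, with $T\le4$ if $\kappa=1$. There is $C_0=C_0(X,T)$ with the following property. Given frequency cutoffs $\chi\prec\chi_1$ and $0<\eps<1/10$, for small $h>0$ there are operators $A_j$, $B_j$, independent of $t$ and bounded in number, such that
\begin{equation}\label{fact}
\chi(hP)U(t)=\sum_jA_j\,\chi_1(hP_0)U_0(t)\,B_j+O_{L^2\to L^\infty}(h^\infty)
\end{equation}
uniformly for $-h^{1-\eps}\le t\le T$, and
\begin{equation}\label{AB}
\|A_j\|_{L^p(M)\to L^p(X)}+\|B_j\|_{L^p(X)\to L^p(M)}\lesssim h^{-C_0\eps},\qquad2\le p\le\infty.
\end{equation}
\end{proposition}

\begin{remark}
Hence every frequency-localized estimate from $L^p_x$ to $L^r_tL^q_x$ with $p,q\ge2$ passes from $\R^2$ to polygons, with an arbitrarily small loss. The idea of transferring $L^p$ estimates by intertwining operators goes back to Yajima \cite{Ya}.
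\end{remark}

Our starting point is the method used by Gao, Yin, Zhang and Zheng \cite{GYZZ} for Aharonov--Bohm fields, which builds on \cite{CT,FZZ}. They combine Weber's identity with Schl\"afli's integral for $I_\nu$. This writes a scaling critical kernel as a \emph{geometric} term, which involves the angular wave group up to time $\pi$, plus a \emph{diffractive} term, which is a superposition of free kernels at complex angles.

We do not estimate these two terms separately. For the forward half-wave group we merge them by a deformation of contour, in the manner of Sommerfeld \cite{Som}. What remains involves only real angles and a smooth one-sided cutoff (Section 2). Diffraction by a cone point thereby becomes an average of rotations with total mass $O(\log(1/h))$ (Section 3). Rotations commute with the model wave group, so Duhamel's formula and Egorov's theorem allow us to pass through any number of cone points (Section 4). Finally, at a vertex of a polyhedron the angular wave group is that of a cone surface of curvature one. We insert \eqref{fact} for this surface into the same kernel formula (Section 5).

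\medskip
\noindent\textbf{Notation.} Throughout, $\varrho=h^{1-\eps}$ and $h$ is small. An operator is \emph{negligible} if its $L^2\to L^2$ norm is $O(h^N)$ for all $N$, uniformly in the parameters. We write $S\equiv S'$ if $S-S'$ is negligible. Implicit constants may depend on $\eps$, but the constants $C$ in exponents $h^{-C\eps}$ do not.

\section{Construction of the wave kernel on cones}

\subsection{Functional calculus}
Gluing two copies of $\Omega$ along the boundary gives its double. The Dirichlet and Neumann Laplacians are the restrictions of the Laplacian of the double to odd and even functions, so it is enough to prove the theorems on the double. For $d=2$ the double is a flat cone surface. For $d=3$ each point of it has a neighborhood isometric to a ball about the tip of a cone $C(Y)$, with metric $dr^2+r^2g_Y$, where $Y$ is a cone surface of curvature one.

All these spaces, and the $M_\beta$, are uniformly locally bi-Lipschitz to $\R^d$. Hence
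\begin{equation}\label{sob}
\|(1+h^2P^2)^{-1}\|_{L^2\to L^\infty}\lesssim h^{-d/2},\qquad 0<h\le1,
\end{equation}
and $\cos(tP)$ propagates at unit speed. The next lemma is the standard consequence \cite{CGT}.

\begin{lemma}\label{lem:fc}
For a frequency cutoff $\chi$ and every $N$,
\[
|\chi(hP)U(t)(x,y)|\lesssim h^{-d}\big(1+h^{-1}(\dist(x,y)-|t|)_+\big)^{-N}.
\]
In particular $\|\chi(hP)U(t)\|_{L^p\to L^p}\lesssim(1+|t|/h)^d$ for all $p$. Up to $O(h^\infty)$, the kernel depends only on the ball of radius $|t|+c$ about either point, for any fixed $c>0$.
\end{lemma}

\begin{proof}
The Fourier transform of the even function $\chi(h|\lambda|)e^{-it|\lambda|}$ decays rapidly, at scale $h$, away from $\pm t$. Write the operator as a superposition of the $\cos(uP)$ and cut smoothly in $|u|$. Use finite speed for the inner part and \eqref{sob} for the outer part.
\end{proof}

On $M$ and in $X^\circ$ we use the semiclassical calculus \cite{Zw}. A \emph{$\Psi$DO} will mean a semiclassical pseudodifferential operator whose symbol is bounded in $C^\infty$ and supported in a fixed compact subset of the cotangent bundle. Its kernel is $O(h^{-2}(1+\dist/h)^{-N})$, so it is uniformly bounded on every $L^p$. By Lemma \ref{lem:fc}, $\chi(hP)$ is a $\Psi$DO on compact subsets of $X^\circ$.

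\subsection{Poisson kernel}
Let $\mu=2\pi/\beta$. The kernel of a function of $P_\beta$ has the form
\begin{equation}\label{modes}
\frac1\beta\sum_{j\in\Z}e^{ij\mu(\theta-\theta')}K_{|j|\mu}(r,r'),
\end{equation}
and we call $K_\nu$ its \emph{mode kernel}. For $\kappa=0$ it is defined for all $\nu\ge0$, as the kernel of the corresponding function of $-\partial_r^2-r^{-1}\partial_r+\nu^2r^{-2}$ on $L^2(r\,dr)$.

For $z\notin(-\infty,1]$, using the principal square root, set
\begin{equation}\label{R}
R_\nu(z)=\int_{-\pi}^{\pi}\frac{e^{-i\nu s}\,ds}{(z-\cos s)^{1/2}}-2\sin(\pi\nu)\int_0^\infty\frac{e^{-\nu b}\,db}{(z+\cosh b)^{1/2}}.
\end{equation}
These are the geometric and the diffractive term. Write $w=w(r)$, $w'=w(r')$, and
\[
z=\frac{r^2+r'^2+\tau^2}{2rr'}\quad(\kappa=0),\qquad z=\frac{\cosh\tau-\cos r\cos r'}{\sin r\sin r'}\quad(\kappa=1).
\]
The following is a form of the Lipschitz--Hankel formula; compare \cite{CT,FZZ}.

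\begin{lemma}\label{lem:poisson}
Let $\operatorname{Re}\tau>0$ and $0\le\operatorname{Im}\tau<\pi$. The mode kernel of $P_\beta^{-1}e^{-\tau P_\beta}$ is $(2\pi)^{-1}(2ww')^{-1/2}R_\nu(z)$. The kernel of $P_0^{-1}e^{-\tau P_0}$ between $(r,s)$ and $(r',0)$ is $(2\pi)^{-1}(2ww')^{-1/2}(z-\cos s)^{-1/2}$.
\end{lemma}

\begin{proof}
We have $\operatorname{Im}z>0$ when $\operatorname{Im}\tau>0$, so by analytic continuation we may take $\tau>0$.

Let $\kappa=0$. Then $\frac12P_\beta^{-1}e^{-\tau P_\beta}$ is the Green kernel of $\R\times M_\beta$ between points whose $\R$-coordinates differ by $\tau$. By Weber's identity, its mode kernel is
\[
\int_0^\infty\frac{1}{(4\pi u)^{1/2}\,2u}\,e^{-\frac{\tau^2+r^2+r'^2}{4u}}I_\nu\Big(\frac{rr'}{2u}\Big)\,du.
\]
Insert Schl\"afli's formula \cite{Wa},
\[
I_\nu(x)=\frac1{2\pi}\int_{-\pi}^\pi e^{x\cos s-i\nu s}\,ds-\frac{\sin(\pi\nu)}\pi\int_0^\infty e^{-x\cosh b-\nu b}\,db,
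\]
and use $\int_0^\infty(4\pi u)^{-1/2}(2u)^{-1}e^{-D^2/4u}du=(2D)^{-1}$. This gives the first claim.

For $\kappa=1$, the cone over $M_\beta$ is the product of $\R$ with the flat cone of angle $\beta$, through the coordinates $(e^\tau\cos r,e^\tau\sin r,\theta)$. Its Green kernel between the radii $e^\tau$ and $1$ is $\frac12e^{-\tau/2}P_\beta^{-1}e^{-\tau P_\beta}$. Now apply the flat formula, in which $D^2=2e^\tau ww'(z-\cos s)$. The second claim is the case $\beta=2\pi$, where the diffractive term vanishes.
\end{proof}

\subsection{One-sided representation}
For $0<\eta\le1/10$, an \emph{$\eta$-cutoff} is a function $\zeta\in C_c^\infty(\R)$ with
\[
\zeta=1\ \text{on }[-\eta,\pi+\eta],\qquad\supp\zeta\subset[-4\eta,\pi+4\eta],\qquad|\zeta^{(k)}|\le C_k\eta^{-k}.
\]

\begin{lemma}\label{lem:contour}
Let $\zeta$ be an $\eta$-cutoff, $\nu\ge0$ and $\operatorname{Im}z>0$. Then
\[
R_\nu(z)=\int_\R\zeta(s)\frac{e^{-i\nu s}}{(z-\cos s)^{1/2}}\,ds+E_\nu(z),
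\]
where, for all $k,N\ge0$ and uniformly up to the real axis,
\begin{equation}\label{E}
|\partial_z^kE_\nu(z)|\le C_{k,N}\,\eta^{-2k-1}(\eta\langle\nu\rangle)^{-N}\langle z\rangle^{-k}.
\end{equation}
\end{lemma}

\begin{proof}
Let $g(s)=(z-\cos s)^{-1/2}e^{-i\nu s}$. Formula \eqref{R} is the integral of $g$ along the path
\[
-\pi-i\infty\ \to\ -\pi\ \to\ \pi\ \to\ \pi-i\infty.
\]
For $b\ge0$ we have $\operatorname{Im}\cos(a-ib)=\sin a\sinh b$. Hence $g$ is holomorphic in the two lower half-strips over $[-\pi,0]$ and $[\pi,2\pi]$, and it is $O(e^{-b/2})$ there as $b\to\infty$. We may therefore move the left vertical ray to any $a\in[-\pi,0]$ and the right one to any $a'\in[\pi,2\pi]$. Averaging with the weights $\zeta'(a)\,da$ and $-\zeta'(a')\,da'$, each of total mass one, gives the stated formula with
\[
E_\nu(z)=i\int_0^\infty\!\!\int_\R\zeta'(a)g(a-ib)\,da\,db.
\]
Since $\partial_bg(a-ib)=-i\partial_ag(a-ib)$, integrating by parts $L$ times in each variable yields
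\[
E_\nu(z)=\frac{i(-i)^L}{L!}\int_0^\infty\!\!\int_\R b^L\zeta^{(L+1)}(a)g(a-ib)\,da\,db.
\]
On $\supp\zeta'$ we have $\sin a\le-\eta/2$. So $|z-\cos(a-ib)|$ is at least $\frac\eta2\sinh b$ and at least $|z|-\cosh b$. Consequently
\[
|z-\cos(a-ib)|\gtrsim\eta\min(b,1)\,(\langle z\rangle+\cosh b).
\]
Differentiate $k$ times in $z$ and take $L=N+k$. Then \eqref{E} follows from $\|\zeta^{(L+1)}\|_{L^1}\lesssim\eta^{-L}$ and $|e^{-i\nu(a-ib)}|=e^{-\nu b}$.
\end{proof}

We next localize in frequency. Given a frequency cutoff $\chi$, write $\chi(\lambda)=\int k(u)e^{iu\lambda}du$. Take $\gamma\in C_c^\infty((-\frac14,\frac14))$ equal to one near $0$, and put
\[
k_h(u)=h^{-1}k(u/h)\gamma(u/\varrho),\qquad m_h(\lambda)=\int k_h(u)e^{iu\lambda}\,du.
\]
Then $m_h(\lambda)=\chi(h\lambda)+O(h^\infty\langle\lambda\rangle^{-\infty})$, so $m_h(P)\equiv\chi(hP)$.

Let $K_\nu(t;r,r')$ be the mode kernel of $m_h(P_\beta)U_\beta(t)$. Let $\KK(s)=\KK(t;r,r',s)$ be the kernel of $m_h(P_0)U_0(t)$ between $(r,s)$ and $(r',0)$. It is even in $s$, and $|\partial_s^l\KK|\lesssim h^{-2-l}$ for $r\le1$. Thus for $\eta=1/10$ and $\nu>0$,
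\begin{equation}\label{tail}
\Big|\int\zeta(s)\KK(s)e^{-i\nu s}ds\Big|\lesssim h^{-2}(h\nu)^{-N}.
\end{equation}

\begin{proposition}[One-sided kernel formula]\label{prop:one}
Let $0<r,r'\le1$ and $\varrho\le t\le1$, and let $\zeta$ be an $\eta$-cutoff. Then
\begin{equation}\label{one}
K_\nu(t;r,r')=\int_\R\zeta(s)\KK(t;r,r',s)e^{-i\nu s}\,ds+(rr')^{-1/2}O\big(h^\infty\langle\nu\rangle^{-\infty}\big)
\end{equation}
in each of the following cases:

\emph{(i)} $\eta=1/10$ and $\min(r,r')\ge\varrho$;

\emph{(ii)} $\nu\gtrsim h^{-\eps}$ and $\eta\gtrsim\nu^{\eps-1}$.

\noindent Moreover, uniformly in $\nu$,
\begin{equation}\label{huy}
K_\nu(t;r,r')=(rr')^{-1/2}O(h^\infty)\qquad\text{if }t\ge2(r+r').
\end{equation}
\end{proposition}

\begin{proof}
We have
\[
m_h(P)U(t)=i\int k_h'(u)P^{-1}U(t-u)\,du,
\]
and $t'=t-u$ lies in $[\frac34t,\frac54t]\subset(0,\pi)$. Apply Lemmas \ref{lem:poisson} and \ref{lem:contour} with $\tau\to it'$, and denote the limiting real value of $z$ by $z(t')$. The difference between $K_\nu$ and the integral in \eqref{one} is
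\begin{equation}\label{err}
\frac{i}{2\pi(2ww')^{1/2}}\int k_h'(u)E_\nu(z(t-u))\,du.
\end{equation}
In case (ii), \eqref{E} gives $E_\nu=O(\nu^{-\infty})$. This suffices, since $\|k_h'\|_{L^1}\lesssim h^{-1}\lesssim\nu^{1/\eps}$.

For the other statements we use the oscillation of $k_h$. As $\chi$ vanishes near $0$, the function $k$ is the $L$-th derivative of a Schwartz function for every $L$. Integration by parts gives, for smooth $e$,
\begin{equation}\label{ibp}
\Big|\int k_h'(u)e(t-u)\,du\Big|\lesssim h^{-1+\eps L}\max_{l\le L}\ \sup_{|t'-t|\le\varrho/4}\varrho^l|e^{(l)}(t')|.
\end{equation}
For both values of $\kappa$,
\[
|z'(t')|\lesssim\frac{t'}{rr'},\qquad|z^{(l)}(t')|\lesssim\frac1{rr'}\quad(l\ge2),
\]
and
\[
-z(t')-1\gtrsim\frac{t'^2}{rr'}\gtrsim1\qquad\text{if }t'\ge\tfrac32(r+r').
\]
It follows that $\varrho^l|z^{(l)}(t')|\lesssim\langle z(t')\rangle$ for $l\ge1$, provided that $t'\ge\frac32(r+r')$ or $\min(r,r')\ge\varrho$. In either situation, for $\eta=1/10$, the bounds \eqref{E} and \eqref{ibp} show that \eqref{err} is $(rr')^{-1/2}O(h^\infty\langle\nu\rangle^{-\infty})$. This proves (i).

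If $t\ge2(r+r')$, then also $|z(t')-\cos s|\gtrsim\langle z(t')\rangle$ for all real $s$. So the same argument applies to $(z-\cos s)^{-1/2}$ in place of $E_\nu$. It gives $\KK=(rr')^{-1/2}O(h^\infty)$, and \eqref{huy} follows.
\end{proof}

\section{Factorization near a cone point}

Fix frequency cutoffs $\chi\prec\chi_1\prec\chi_2$, and on any of our surfaces write
\[
V(t)=\chi_1(hP)U(t),\qquad W(t)=\chi_2(hP)U(t).
\]
We denote by $\one_R$ the indicator function of $\{r<R\}$, and by $\one_*$ that of $\{\varrho\le r\le1\}$.

\subsection{Diffraction as an average of rotations}
Choose a smooth partition of unity $\{\varphi_a\}$ on $\R/\beta\Z$, with $\varphi_a$ supported in $|\theta-\theta_a|<\min(1/10,\beta/4)$. Let $\Phi_a$ be multiplication by $\varphi_a(\theta)$, followed by the isometric identification of this sector of $M_\beta$ with the sector of $M$ having the same coordinates.

Fix $\zeta_0\in C_c^\infty((-\frac3{10},\pi+\frac3{10}))$ equal to one on $[-\frac15,\pi+\frac15]$. For a function $v$ on $M$, viewed as $2\pi$-periodic in $\theta$, define a function on $M_\beta$ by
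\[
J_{a,\pm}v(r,\theta)=\sum_{m\in\Z}\zeta_0\big(\pm(\theta+m\beta-\theta_a)\big)\,v(r,\theta+m\beta).
\]
Both $\Phi_a$ and $J_{a,\pm}$ are bounded on every $L^p$.

Finally, let $\Pi_+$ and $\Pi_-$ multiply the mode $e^{ij\mu\theta}$ by $\one_{j\ge0}\,\gamma(h^2j)$ and $\one_{j<0}\,\gamma(h^2j)$ respectively. Decomposing these multipliers dyadically, we see that
\begin{equation}\label{Pi}
\Pi_\pm v(r,\theta)=\int_0^\beta\omega_\pm(\alpha)v(r,\theta-\alpha)\,d\alpha,\qquad\|\omega_\pm\|_{L^1}\lesssim\log(1/h).
\end{equation}

\begin{lemma}\label{lem:rot}
For $\varrho\le t\le1$,
\[
\one_*V_\beta(t)\one_*\equiv\sum_{a,\pm}\one_*\Pi_\pm J_{a,\pm}\,V_0(t)\,\Phi_a\one_*.
\]
\end{lemma}

\begin{proof}
We use Proposition \ref{prop:one}(i) for the cutoff $\chi_1$. Fix $\theta'\in\supp\varphi_a$. The functions $s\mapsto\zeta_0(s\pm(\theta'-\theta_a))$ are $\frac1{10}$-cutoffs, uniformly in $\theta'$. Use the upper sign for $j\ge0$ and the lower sign for $j<0$, and substitute $\theta=\theta'\pm s$ in \eqref{one}. Since $\KK$ is even,
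\[
e^{-ij\mu\theta'}K_{|j|\mu}=\int_\R\zeta_0\big(\pm(\theta-\theta_a)\big)\KK(\theta-\theta')e^{-ij\mu\theta}\,d\theta+O(h^\infty\langle j\rangle^{-\infty}).
\]
The integral is $\beta$ times the $j$-th Fourier coefficient of $J_{a,\pm}\KK(\cdot-\theta')$. Now sum over $j$ as in \eqref{modes}. By \eqref{tail}, inserting the factor $\gamma(h^2j)$ changes the kernel by $O(h^\infty)$.
\end{proof}

\subsection{The local factorization}
A \emph{chart operator} is an operator from functions on $X$ to functions on $M$ of the following form: a $\Psi$DO whose kernel is compactly supported in $O\times O$, for an open set $O\subset X^\circ$, followed by an isometric embedding $O\to M$.

\begin{lemma}\label{lem:local}
Let $\delta\le1/20$, and identify a ball $B(x_0,5\delta)\subset X$ isometrically with $\{r<5\delta\}\subset M_\beta$. Let $\psi$ be bounded, smooth on $X^\circ$ and supported in $\{r<\delta\}$. There are finitely many operators $A_\ell,B_\ell$, with $L^p$ norms $O(h^{-C\eps})$ for $2\le p\le\infty$, such that
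\begin{equation}\label{local}
\psi V_\beta(t)\one_{5\delta}\equiv\sum_\ell A_\ell V_0(t)B_\ell,\qquad15\varrho\le t\le1.
\end{equation}
They have the following properties.

\emph{(a)} $A_\ell\equiv A_\ell\one_{2\delta}$ and $B_\ell\equiv\one_{6\delta}B_\ell$.

\emph{(b)} If $G$ is a $\Psi$DO compactly supported in $\{2\delta<r<5\delta\}$, then $B_\ell G$ is, up to a negligible error, zero or a chart operator. Its embedding preserves $r$, and its microsupport comes from that of $G$.

\emph{(c)} For every chart operator $Q$ and every $T>0$,
\begin{equation}\label{tame}
\sup_{|u|\le T}\|W_0(-u)\,QA_\ell\,V_0(u)\|_{L^p(M)\to L^p(M)}\lesssim\log(1/h).
\end{equation}
\end{lemma}

\begin{proof}
If $\beta=2\pi$, take the single pair $A=\psi$, $B=\one_{5\delta}$. Otherwise we must add the region $r<\varrho$, which Lemma \ref{lem:rot} omits. We do so by waiting until the wave has left it.

Let $t_1=5\varrho$. By \eqref{huy}, $\one_\varrho W_\beta(t_1)\one_\varrho$ is negligible. Together with Lemma \ref{lem:fc}, this shows that
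\[
L_1:=\one_\varrho W_\beta(t_1)\equiv L_1\one_*,\qquad N_1:=W_\beta(t_1)\one_\varrho\equiv\one_*N_1.
\]
Put $L_0=N_0=I$. Since $V_\beta(t)=V_\beta(t-t_1)W_\beta(t_1)=W_\beta(t_1)V_\beta(t-t_1)$, we obtain
\[
\psi V_\beta(t)\one_{5\delta}\equiv\sum_{m,n\in\{0,1\}}\psi L_m\one_*V_\beta\big(t-(m+n)t_1\big)\one_*N_n\one_{5\delta}.
\]
Lemma \ref{lem:rot} applies to each term when $t\ge15\varrho$. It gives \eqref{local} with $\ell=(m,n,a,\pm)$ and
\[
A_\ell=\psi L_m\one_*\Pi_\pm J_{a,\pm}W_0(-t_1)^m,\qquad B_\ell=W_0(-t_1)^n\Phi_a\one_*N_n\one_{5\delta}.
\]
The operators $W(\pm t_1)$ have $L^p$ norm $O(h^{-2\eps})$ and move supports by $O(\varrho)$, up to negligible errors. With \eqref{Pi}, this proves the norm bounds and (a). For (b), note that $B_\ell G=0$ if $n=1$ and $B_\ell G=\Phi_aG$ if $n=0$.

We turn to (c). The kernel of $Q$ is supported at a fixed distance from the cone points, so $QA_\ell=0$ if $m=1$. Let $m=0$. Any two isometric embeddings of a small disc into $M$ differ by an isometry of $M$. Hence, by \eqref{Pi} and the definition of $J_{a,\pm}$, the operator $QA_\ell$ is an average with total mass $O(\log(1/h))$ of finite sums of operators $Q'\mathcal I$. Here $\mathcal I$ is composition with an isometry of $M$, and $Q'$ ranges over a bounded set of $\Psi$DOs on $M$. If $\beta=2\pi$, then $QA$ is itself such a finite sum. Since $\mathcal I$ commutes with $V_0(u)$,
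\[
W_0(-u)Q'\mathcal I\,V_0(u)=\big[W_0(-u)Q'V_0(u)\big]\mathcal I.
\]
By Egorov's theorem the bracket is a $\Psi$DO, uniformly for $|u|\le T$. This proves \eqref{tame}.
\end{proof}

\section{The proof of the estimates on surfaces}

\subsection{Proof of Proposition \ref{prop:fact}}
Cover $X$ by finitely many balls $B(x_i,\delta_i)$ as in Lemma \ref{lem:local}. Take a subordinate partition of unity $\{\psi_i\}$ and let $\delta_*=\min_i\delta_i$. For $T\ge0$, consider the statement
\[
(\mathrm F_T)\qquad\chi(hP)U(t)\equiv\sum_jA_jV_0(t)B_j\quad\text{for }15\varrho\le t\le T,
\]
where each $A_j$ is one of the left factors of Lemma \ref{lem:local}, and $\|B_j\|_{L^p\to L^p}\lesssim h^{-C\eps}$ for $2\le p\le\infty$. The statement $(\mathrm F_0)$ is empty. We show that $(\mathrm F_T)$ implies $(\mathrm F_{T'})$ for $T'=T+\delta_*/2$, provided that $T'\le5$ when $\kappa=1$.

\medskip
\textbf{Step 1: Undoing the free evolution.} We claim that for every chart operator $Q$,
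\begin{equation}\label{undo}
\sup_{0\le u\le T}\|W_0(-u)\,Q\,\chi(hP)U(u)\|_{L^p(X)\to L^p(M)}\lesssim h^{-C\eps}.
\end{equation}
For $u\le15\varrho$ this follows from Lemma \ref{lem:fc}. For larger $u$, insert $(\mathrm F_T)$ and use \eqref{tame}. The negligible error is harmless, because $L^p(X)\subset L^2(X)$ and $W_0(-u):L^2\to L^p$ has norm $O(h^{-1})$.

\medskip
\textbf{Step 2: Duhamel's formula.} Fix one ball of the cover and drop the index $i$. Let $\Theta(r)$ be smooth, equal to one for $r\le3\delta$ and to zero for $r\ge4\delta$. Let $F$ be a frequency cutoff with $F(\lambda)=\lambda$ on $\supp\chi_1$. Put
\[
S(u)=\chi(hP)U(u),\qquad G=ih^{-1}[F(hP_\beta),\Theta]\,\one_{5\delta}.
\]
By Lemma \ref{lem:fc}, up to a negligible error $G$ is a $\Psi$DO microsupported over $3\delta\le r\le4\delta$, at nonzero frequencies.

We have $i\partial_uS=h^{-1}F(hP)S$ and $\Theta F(hP)\equiv\Theta F(hP_\beta)\one_{5\delta}$. Therefore
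\[
\partial_u\big(V_\beta(t-u)\Theta S(u)\big)\equiv V_\beta(t-u)GS(u).
\]
Also $\psi V_\beta(0)\Theta S(t)\equiv\psi S(t)$. With $t_*=\max(0,t-20\delta)$ we obtain
\begin{equation}\label{duh}
\psi S(t)\equiv\psi V_\beta(t-t_*)\Theta S(t_*)+\int_{t_*}^t\psi V_\beta(t-u)GS(u)\,du.
\end{equation}

For $15\varrho\le t\le T'$, the first term satisfies
\begin{equation}\label{first}
\psi V_\beta(t-t_*)\Theta S(t_*)\equiv\sum_\ell A_\ell V_0(t)B_\ell\Theta\chi(hP).
\end{equation}
Indeed, for $t\le20\delta$ this is \eqref{local}. For $t\ge20\delta$ the left side is negligible by \eqref{huy}. The right side is negligible too, by Lemma \ref{lem:local}(a), since no geodesic of $M$ of length $t\in[20\delta,T']$ joins $\{r\le6\delta\}$ to $\{r\le2\delta\}$.

In the integral in \eqref{duh} we may replace $\psi V_\beta(t-u)G$ by $\sum_\ell A_\ell V_0(t-u)B_\ell G$. For $t-u\ge15\varrho$ this is again \eqref{local}. For $0\le t-u\le15\varrho$ both expressions are negligible by Lemma \ref{lem:fc}.

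\medskip
\textbf{Step 3: Removing $t$ from the limits of integration.} Split $G\equiv G_{\rm in}+G_{\rm out}$. We arrange that the radial velocity $\dot r$ of the unit speed geodesics satisfies $\dot r\le-1/10$ on the microsupport of $G_{\rm in}$, and $\dot r\ge-1/5$ on that of $G_{\rm out}$.

A geodesic of $M$ which starts in $3\delta\le r\le4\delta$ with $\dot r\ge-1/5$ stays outside $\{r\le2\delta\}$ for times in $[0,20\delta]$. By Lemma \ref{lem:local}(a),(b) and propagation of singularities on $M$, the contribution of $G_{\rm out}$ is negligible.

A geodesic which starts there with $\dot r\le-1/10$ can lie in $\{r\le2\delta\}$ only at times in $[\delta,6\delta]$, taken modulo $2\pi$ if $\kappa=1$. Hence
\[
A_\ell V_0(v)B_\ell G_{\rm in}\equiv0\qquad\text{for }v\in[-T,\delta/2]\cup[20\delta,T'].
\]
If $t\le T'$ and $u$ belongs to exactly one of the intervals $[t_*,t]$ and $[0,T]$, then $v=t-u$ lies in this set. So we may replace $\int_{t_*}^t$ by $\int_0^T$.

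Since $V_0(t-u)=V_0(t)W_0(-u)$, combining this with \eqref{first} gives
\[
\psi S(t)\equiv\sum_\ell A_\ell V_0(t)\Big[B_\ell\Theta\chi(hP)+\int_0^TW_0(-u)\,B_\ell G_{\rm in}\,\chi(hP)U(u)\,du\Big]
\]
for $15\varrho\le t\le T'$. The bracket does not depend on $t$. Its $L^p$ norm is $O(h^{-C\eps})$ by Lemma \ref{lem:local}(b) and \eqref{undo}. Summing over the partition of unity proves $(\mathrm F_{T'})$.

\medskip
\textbf{Step 4: Conclusion.} The number of iterations needed depends only on $X$ and $T$. So we obtain $(\mathrm F_{T+1/2})$ for the $T$ of the proposition, with an exponent $C$ independent of $\eps$. For $-\varrho\le t\le T$,
\[
\chi(hP)U(t)=\chi(hP)U(t+16\varrho)V(-16\varrho)\equiv\sum_jA_jV_0(t)\big[W_0(16\varrho)B_jV(-16\varrho)\big].
\]
The two new factors cost $h^{-4\eps}$ on $L^p$. Finally, multiply on the left by $\chi_1(hP)$ and absorb it into $A_j$. The left side is unchanged, and by \eqref{sob} the error becomes $O(h^\infty)$ from $L^2$ to $L^\infty$. This proves \eqref{fact} and \eqref{AB}.\qed

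\subsection{Proof of Theorem \ref{thm:2}}\label{sec:LP}
We work on a flat cone surface $X$ and decompose $f$ dyadically in $P=\sqrt\Delta$. The low frequencies span a finite dimensional space of bounded functions. Lemma \ref{lem:fc} gives
\[
\|\chi_1(hP)(1+\Delta)^{-\sigma/2}\|_{L^p\to L^p}\lesssim h^\sigma.
\]
The conditions on $\sigma$ are open, so \eqref{LS} follows once we show, for all $\sigma>\sigma_2(p)$ and small $h$, that
\begin{equation}\label{dyadic}
\|\chi(hP)U(t)g\|_{L^p([0,T]\times X)}\lesssim h^{-\sigma}\|g\|_{L^p(X)}.
\end{equation}
Take $\sigma_2(p)<\sigma'<\sigma$. By \eqref{LS-E} for $d=2$ and rescaling,
\[
\|\chi_1(hP_0)U_0(t)v\|_{L^p([0,T]\times\R^2)}\lesssim h^{-\sigma'}\|v\|_{L^p(\R^2)}.
\]
The operators $A_j$ and $B_j$ in \eqref{fact} do not depend on $t$. Hence the left side of \eqref{dyadic} is $O(h^{-\sigma'-2C_0\eps})\|g\|_{L^p}$, and it remains to take $\eps$ small.

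The same argument, with \eqref{fixed-E} in place of \eqref{LS-E}, proves \eqref{fixed} for $p\ge2$. The case $p<2$ follows by duality.\qed

\section{Proof of Theorem \ref{thm:3}}

Cover the double of $\Omega$ by finitely many balls $B(x_i,\delta_i)$ such that $B(x_i,8\delta_i)$ is isometric to a ball about the tip of a cone $C(Y_i)$. Let $T=\min_i\delta_i$. By a partition of unity, Lemma \ref{lem:fc}, rescaling and the dyadic argument of Section \ref{sec:LP}, the theorem reduces to the following statement.

\begin{proposition}
Let $Z=C(Y)$ be one of these cones, let $2\le p<\infty$, and let $g$ be supported in $\{r\le1/4\}$. If \eqref{LS-E} holds in $\R^3$ for this $p$, then
\[
\|\chi(hP)U(t)g\|_{L^p([0,1/4]\times Z)}\lesssim h^{-\sigma}\|g\|_{L^p(Z)},\qquad\sigma>\sigma_3(p).
\]
Without this hypothesis,
\[
\sup_{0\le t\le1/4}\|\chi(hP)U(t)g\|_{L^p(Z)}\lesssim h^{-\sigma}\|g\|_{L^p(Z)},\qquad\sigma>1-\tfrac2p.
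\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:fc}, the times $t\le\varrho$ cost only $h^{-3\eps}$, so we assume $t\ge\varrho$. The same lemma allows us to replace the operator by $\chi_1(hP)\one_1\chi(hP)U(t)\one_1$. The factor $\chi_1(hP)$ is bounded on $L^p$, and maps $L^2$ to $L^p$ with norm $O(h^{-3/2})$. It therefore suffices to estimate $\one_1\chi(hP)U(t)\one_1$ modulo negligible operators.

Let $H=\sqrt{\Delta_Y+1/4}$, and let $H_0$ be the same operator on $\mathbb S^2$. By separation of variables, the kernel of $m_h(P)U(t)$ with respect to $r'^2dr'$, with values in operators on $L^2(Y)$, is
\[
(rr')^{-1/2}K_H(t;r,r').
\]
Here $K_\nu$ is the flat mode kernel of Section 2. Replacing $H$ by $H_0$ gives the kernel of the same operator on $\R^3$. Note that a kernel whose operator norm on $L^2(Y)$ is $(rr')^{-1}O(h^\infty)$ defines a negligible operator on $\{r\le1\}$.

We decompose in the angular frequency:
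\[
1=\phi_{\rm low}(H)+\sum_{h^{-\eps}\le2^k\le h^{-2}}\phi(2^{-k}H)+\phi_{\rm high}(H).
\]
Here $\phi$ is a frequency cutoff, $\phi_{\rm low}$ is supported in $\nu\lesssim h^{-\eps}$, and $\phi_{\rm high}$ is supported in $\nu\gtrsim h^{-2}$. The last part is negligible, by Proposition \ref{prop:one}(ii) with $\eta=1/10$ and \eqref{tail}.

\medskip
\textbf{Case I: $h^{-\eps}\le2^k\le h^{-2}$.} Put $\hbar=2^{-k}$ and $\eta=\hbar^{1-\eps}/4$. Take an $\eta$-cutoff $\zeta$ and a frequency cutoff $\phi_1\succ\phi$. Then $\sup\!\big(\supp\zeta\big)\le4$ and $\inf\!\big(\supp\zeta\big)\ge-\hbar^{1-\eps}$. Proposition \ref{prop:fact} for the surface $Y$ gives, for $s\in\supp\zeta$,
\[
\phi(\hbar H)e^{-isH}=\sum_jA_j\,\phi_1(\hbar H_0)e^{-isH_0}B_j+O(\hbar^\infty).
\]
The error is $O(h^\infty)$ because $\hbar\le h^\eps$. Now apply Proposition \ref{prop:one}(ii) twice, first on $Y$ and then on $\mathbb S^2$. Up to errors of size $(rr')^{-1/2}O(h^\infty)$,
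\begin{align*}
\phi(\hbar H)K_H&=\int\zeta(s)\KK(s)\,\phi(\hbar H)e^{-isH}\,ds\\
&=\sum_jA_j\Big(\int\zeta(s)\KK(s)\,e^{-isH_0}\,ds\Big)\phi_1(\hbar H_0)B_j\\
&=\sum_jA_j\,K_{H_0}\,\phi_1(\hbar H_0)B_j.
\end{align*}
In terms of operators on $Z$ and $\R^3$, this says that
\[
\one_1\phi(\hbar H)\chi(hP)U(t)\one_1\equiv\sum_j\one_1A_j\,\chi(h|D|)e^{-it|D|}\,\phi_1(\hbar H_0)B_j\one_1,
\]
where $|D|=\sqrt{\Delta_{\R^3}}$. The operators $A_j$ and $\phi_1(\hbar H_0)B_j$ act only on the angular variable and do not depend on $t$. By \eqref{AB} and $\hbar\ge h^2$, their $L^p$ norms are $O(h^{-2C_0\eps})$. So \eqref{LS-E} and \eqref{fixed-E} give the two required bounds, with an extra factor $h^{-4C_0\eps}$. There are $O(\log(1/h))$ values of $k$.

\medskip
\textbf{Case II: $\nu\lesssim h^{-\eps}$.} By \eqref{sob} on $Y$, there are $O(h^{-2\eps})$ eigenvalues of $H$ in this range, and the normalized eigenfunctions are $O(h^{-\eps})$ in $L^\infty$. So it is enough to treat a single eigenvalue $\nu\ge1/2$, with constants polynomial in $\nu$.

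We can write
\[
x^{-1/2}J_\nu(x)=\sum_\pm e^{\pm ix}a_\pm(x),\qquad|(x\partial_x)^la_\pm(x)|\lesssim\nu^C(1+x)^{-1},\quad l\le2.
\]
For $x\ge\nu^2$ this follows from the integral representation \cite{Wa}
\[
H^{(1)}_\nu(x)=\Big(\frac2{\pi x}\Big)^{\frac12}\frac{e^{i(x-\frac{\pi\nu}2-\frac\pi4)}}{\Gamma(\nu+\frac12)}\int_0^\infty e^{-u}u^{\nu-\frac12}\Big(1+\frac{iu}{2x}\Big)^{\nu-\frac12}du.
\]
For $x\le2\nu^2$ it follows from $|J_\nu(x)|\lesssim\min(1,x^{1/2})$ and $xJ_\nu'=\nu J_\nu-xJ_{\nu+1}$.

The radial kernel of $\chi(hP)U(t)$ on this mode is
\[
(rr')^{-1/2}\int_0^\infty\chi(h\lambda)e^{-it\lambda}J_\nu(\lambda r)J_\nu(\lambda r')\lambda\,d\lambda.
\]
Integrating by parts twice, we bound it by
\[
\frac{C\nu^C}{(r+h)(r'+h)}\sum_{\pm,\pm}h^{-1}\big(1+h^{-1}|t\pm r\pm r'|\big)^{-2}.
\]
Let $f$ be a radial profile supported in $r'\le1$. Since $p\ge2$, we have $\|r'f\|_{L^p(dr')}\le\|f\|_{L^p(r'^2dr')}$. By Young's inequality, the image $v$ of $f$ satisfies
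\[
|v(t,r)|\lesssim\frac{\nu^C}{r+h}\sum_\pm\tilde f(t\pm r)
\]
for some $\tilde f\ge0$ with $\|\tilde f\|_{L^p(\R)}\lesssim\|f\|_{L^p(r'^2dr')}$.

For the space-time estimate, integrate first in $t$ and use
\[
\Big(\int_0^1\frac{r^2\,dr}{(r+h)^p}\Big)^{1/p}\lesssim h^{-\sigma_3(p)}\log(1/h).
\]
For the fixed-time estimate, use $\sup_{r>0}r^{2/p}(r+h)^{-1}\le h^{-(1-2/p)}$.

In both cases the total extra loss is $h^{-C\eps}$, with $C$ independent of $\eps$. Taking $\eps$ small completes the proof of the proposition, and hence of Theorem \ref{thm:3}.
\end{proof}

\end{document}
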